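\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\de}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hc}{\dot H^{n/2-1}}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gp}{\mathfrak p}
\newcommand{\ee}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[The wave map flow modulo gauge]{Uniform continuity of the wave map flow modulo gauge characterizes locally symmetric targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
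\subjclass[2020]{35L70, 58J45, 53C35}
\keywords{Wave map, solution operator, critical regularity, Coulomb gauge, symmetric space}

\begin{abstract}
We determine the complete targets for which the wave map flow on $\R\times\R^n$, $n\ge2$, is uniformly continuous in the critical Sobolev norm, once the dependence on embeddings and frames is removed. If the target is not locally symmetric, then even $|\de_tu|$, $|\nabla_xu|$ and the energy density fail to be uniformly continuous functions of the data on every neighbourhood of a constant map. If it is locally symmetric, the small data flow in the Coulomb gauge is Lipschitz, and in fact real analytic, uniformly in time.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a smooth connected Riemannian manifold of dimension $d$, with curvature tensor $R$, and let $n\geq2$. A map $u:\R\times\R^n\to N$ is a \emph{wave map} if it is stationary for the action $\int\langle\de_\alpha u,\de^\alpha u\rangle\,dt\,dx$, where indices are raised with the Minkowski metric of signature $(+,-,\dots,-)$. In local coordinates this reads
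\begin{equation}\label{wm}
 \square u^i+\Gamma^i_{jk}(u)\,Q(u^j,u^k)=0,\qquad
 \square=\de_t^2-\Delta,\quad Q(\phi,\psi)=\de^\alpha\phi\,\de_\alpha\psi .
\end{equation}
We prescribe $u(0)=u_0$, $\de_tu(0)=u_1$, and write $\de=(\de_t,\nabla_x)$. The scaling of \eqref{wm} preserves the norm of $\dot H^{n/2}\times\Hc$. The following is known about the dependence of $u$ on its data.
\begin{itemize}
\item The problem can be solved by iteration in $H^s\times H^{s-1}$ for $s>n/2$ (Klainerman, Machedon and Selberg \cite{KM,KS}), and for small data in the critical Besov space $\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$ (Tataru \cite{Tat1,Tat2}).
\item Smooth data which are small in the critical Sobolev norm have global smooth solutions. This is due to Tao \cite{T1,T2} for spheres, and to \cite{KR,NSU,SS,Kr,Tat3} for other targets. Tataru \cite{Tat3} also proved continuous dependence, for uniformly embedded targets.
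\item In the critical Sobolev norm the solution map need not be twice differentiable (Keel and Tao \cite{KT}). D'Ancona and Georgiev \cite{DG} proved that it is not uniformly continuous near the constant $p$, if $N\subset\R^m$ has a geodesic whose acceleration in $\R^m$ is nonzero at $p$. For the ill-posedness when $n=1$ see \cite{T0}.
\item For $n\ge4$, and for compact groups and symmetric spaces, Nahmod, Stefanov and Uhlenbeck \cite{NSU} proved that a Coulomb gauge version of the system is well posed for small critical data. They point out that this system does not close when the curvature is variable.
\end{itemize}

The examples of \cite{DG} have the form $u=\gamma\circ v$, with $\gamma$ a unit speed geodesic and $\square v=0$. For such maps $|\de u|=|\de v|$. Their instability comes from the turning of $\gamma'$ in $\R^m$, and it disappears in a frame parallel along $\gamma$. Is there an instability which no choice of embedding or frame can remove? We show that there is one precisely when $\nabla R\not\equiv0$.

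Fix $p\in N$. Let $\mathcal W(r,T)$ be the set of smooth wave maps on $[0,T]\times\R^n$ with
$$u_0\equiv p,\qquad u_1\in C_0^\infty(\R^n;T_pN),\qquad\|u_1\|_{H^{n/2-1}}<r.$$
The letter $D$ stands for any one of $\de_t$, $\nabla_x$, $\de$. The length $|Du|$ is measured with $g$, so that $|\de u|^2$ is twice the energy density.

\begin{thm}\label{thm1}
Let $n\ge2$, let $N$ be complete and let $p\in N$.

\emph{(i)} Assume that $N$ is not locally symmetric. For all $r,T>0$ there are $c>0$ and $u^{(j)},v^{(j)}\in\mathcal W(r,T)$ such that $\|u_1^{(j)}-v_1^{(j)}\|_{H^{n/2-1}}\to0$, while for each choice of $D$ and all $j$
\begin{equation}\label{jump}
 \sup_{0\le t\le T}\big\|\,|Du^{(j)}(t)|-|Dv^{(j)}(t)|\,\big\|_{L^n}\ge c .
\end{equation}

\emph{(ii)} Assume that $N$ is locally symmetric. There are $r,C>0$ such that all data $(p,u_1)$ with $u_1\in C_0^\infty$ and $\|u_1\|_{\Hc}<r$ have global smooth solutions, and any two of these satisfy
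$$\sup_{t\in\R}\big\|\,|Du(t)|-|Dv(t)|\,\big\|_{L^n}\le C\|u_1-v_1\|_{\Hc}.$$
\end{thm}

Recall that $\Hc\subset L^n$. Thus \eqref{jump} rules out uniform continuity with values in $C([0,T];\dot H^{n/2})$ or $C^1([0,T];\Hc)$ for every isometric embedding. It also rules it out for the components of $\de u$ in any orthonormal frame, however the frame is made to depend on $u$, and for the energy density in $L^{n/2}$. Part (i) applies to every complete surface of nonconstant curvature, and also to homogeneous spaces such as the non-round Berger spheres.

Part (ii) is a consequence of a stronger result, in which the initial position may vary too. Passing to the universal cover, let $N$ be a simply connected symmetric space. Let $G$ be its isometry group and $\mathfrak g=\gk\oplus\gp$ the Cartan decomposition at $p$, with $\gp=T_pN$. By a \emph{frame} along $u$ we mean a map $U$ into $G$ with $u=U\cdot p$. If we split
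$$U^{-1}\de_\alpha U=A_\alpha+\psi_\alpha\in\gk\oplus\gp,$$
then $A$ is the connection form, and $\psi_\alpha=U_*^{-1}\de_\alpha u$ represents $\de_\alpha u$ in the orthonormal frame $U_*:T_pN\to T_uN$. For Cauchy data, a frame $U_0$ along $u_0$ defines $A_j,\psi_j$ for $1\le j\le n$, and we put $\psi_0=(U_0)_*^{-1}u_1$. The frame is \emph{Coulomb} if $\sum_j\de_jA_j=0$.

\begin{thm}\label{thm2}
Let $n\ge2$ and let $N$ be a simply connected symmetric space. There are $\ep,C>0$ with the following property. Suppose that the smooth data $(u_0,u_1)$ have a smooth Coulomb frame in which
$$\|\psi\|_{\Hc}+\|A\|_{\Hc}<\ep,\qquad \psi,A\in\dot H^{n/2+2}.$$
Then the solution is global and smooth. Each $u(t)$ has a Coulomb frame, equal to the given one at $t=0$, such that the components $\Psi(t)$ of $\de u(t)$ satisfy, for any two such data,
\begin{equation}\label{lip}
 \sup_{t\in\R}\|\Psi(t)-\Psi'(t)\|_{\Hc}\le C\|\psi-\psi'\|_{\Hc}.
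\end{equation}
Moreover, $\psi\mapsto\Psi$ is the restriction of a real analytic map from a ball of $\Hc$ into $C_b(\R;\Hc)$.
\end{thm}

\begin{remark}
For $n\ge4$ and compact $N$, estimate \eqref{lip} is essentially contained in \cite{NSU}. The point of Theorem \ref{thm2} is that it covers $n=2,3$ and all symmetric targets. For hyperbolic targets and $n=2$, see also the stability theory in \cite{KrS}. We take smallness in a Coulomb frame as the definition of small data. The construction of such frames, which goes back to Uhlenbeck, is discussed in \cite{NSU,SS} and is not needed here.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1}(i) retains an idea of \cite{DG}: a free wave can be small in the critical norm and yet of size one at a point, where a second wave is then made to concentrate. Our solutions, however, cannot lie on a geodesic, and we have to follow a nonlinear wave through its focus. Theorem \ref{thm2} is proved by a contraction argument in the function spaces of \cite{Tat2,T2}, applied to new unknowns. These are inspired by Tao's frames built one frequency at a time \cite{T1,T2}, and by his caloric gauge \cite{T3}.
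\end{remark}

\begin{remark}
Theorem \ref{thm1} remains true if the data are measured in $B^{n/2-1}_{2,q}$ with $1<q\le2$. For (ii) this follows by embedding. For (i), the bound $K^{-1/2}$ in \eqref{zb} below becomes $K^{1/q-1}$ in the Besov norm. Compare the case $q=1$ in \cite{Tat1,Tat2}.
\end{remark}

The instability is present near every smooth datum, and for this completeness is not needed. The first part of the next statement contains the main theorem of \cite{DG}. Its hypothesis cannot be weakened, since for an affine target the system is linear.

\begin{prop}\label{prop1}
Let $n\ge2$, let $N\subset\R^m$ be a connected submanifold, and let $f=(f_0,f_1)$ be smooth data, equal to $(p,0)$ outside a compact set. Suppose that $N$ is not an open subset of an affine subspace. For all $r,T>0$ there are $T'\in(0,T]$, $c>0$ and smooth wave maps $u^{(j)},v^{(j)}$ on $[0,T']\times\R^n$, with data within distance $r$ of $f$ in $H^{n/2}\times H^{n/2-1}$, such that
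$$u_0^{(j)}=v_0^{(j)},\qquad\|u_1^{(j)}-v_1^{(j)}\|_{H^{n/2-1}}\to0,\qquad
\sup_{0\le t\le T'}\|D(u^{(j)}-v^{(j)})(t)\|_{L^n}\ge c$$
for each $D$. If $N$ is not locally symmetric, they can be chosen to satisfy \eqref{jump} on $[0,T']$.
\end{prop}

Below, $P_j$ ($j\in\Z$) are the Littlewood--Paley projections in $x$, and $a_+=\max(a,0)$.

\section{Proof of Theorem \ref{thm1}(i)}\label{sec2}

We first find a geodesic from $p$ along which the curvature changes.

\begin{lemma}\label{geo}
If $N$ is complete and $R$ is parallel along every geodesic issuing from $p$, then $\nabla R\equiv0$.
\end{lemma}

\begin{proof}
At $p$ we have $\nabla^2_{x,x}R=0$ for all $x$, hence $2\nabla^2_{x,y}R=R(x,y)\cdot R$. Put
$$S(x,y;a,b;c,e)=(R(x,y)\cdot R)(a,b,c,e).$$
This tensor is skew in each pair and symmetric in the last two pairs. By the second Bianchi identity its cyclic sum over $y,a,b$ vanishes. The argument which gives the pair symmetry of a curvature tensor then shows that $S$ is symmetric in the first two pairs. So $S$ is a symmetric trilinear form on $\Lambda^2T_pN=\mathfrak{so}(d)$.

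View $R$ as a symmetric operator on $\mathfrak{so}(d)$. Then $S(\alpha,\alpha,\alpha)$ is a constant multiple of $\langle[R\alpha,\alpha],R\alpha\rangle=0$; this is Walker's identity. Hence $S=0$.

By a classical theorem of \'E.~Cartan, an algebraic curvature tensor with $R(x,y)\cdot R=0$ is the curvature of a symmetric space $(M,g_M)$ at a point $o$ (see \cite[Ch.~IV]{He}). In parallel frames the Jacobi equations along corresponding geodesics from $p$ and $o$ coincide, so $\exp_p^*g=\exp_o^*g_M$. Therefore $N$ is locally isometric to $M$ near the image of each regular point of $\exp_p$. These images are dense, by the theorems of Hopf--Rinow and Sard.
\end{proof}

Call \emph{regular wave} a solution of $\square\phi=0$ with data in $C_0^\infty$. Such a function satisfies (see \cite[\S6.2]{Ho})
\begin{equation}\label{decay}
 |\phi|+\langle|t|-|x|\rangle|\de\phi|\lesssim(1+|t|+|x|)^{-\frac{n-1}2}\langle|t|-|x|\rangle^{-\frac{n-1}2}.
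\end{equation}
Fix a real regular wave $\zeta$ with $\zeta(0,0)=1$. Let $s>0$ and $s_1=2s\|\zeta\|_{L^\infty}$, and let $\gamma$ be a unit speed geodesic with $\gamma(0)=p$, defined on a neighbourhood of $[-s_1,s_1]$.

We use Fermi coordinates along $\gamma$. They define a local diffeomorphism from a neighbourhood of the segment $[-s_1,s_1]\ee\subset\R^d$, $\ee=(1,0,\dots,0)$, into $N$, and we work with the pulled back metric. On the segment the coordinate frame is orthonormal and parallel, and $\Gamma=0$. Hence
\begin{equation}\label{fermi}
 \Gamma(s'\ee+y)=\Gamma_1(s',y)\,y\qquad(|s'|\le s_1,\ |y|\text{ small})
\end{equation}
with $\Gamma_1$ smooth.

Let $h$ be an $\R^d$-valued regular wave and, for an integer $K\ge1$, put
$$z(t,x)=\frac sK\sum_{k=1}^K\zeta(2^{-k}t,2^{-k}x).$$
The wave $z$ will carry the focus of $h$ from $p$ to $\gamma(s)$. Fix an integer $M>n/2+1$ and write
$$\tau=2+|t|,\qquad\ell=\log\tau,\qquad 2^*=\frac{2n}{n-2}\quad(2^*=\infty\text{ if }n=2).$$
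In this section constants may depend on $s,\zeta,h$ and the metric. They do not depend on $K$, unless written $C_K$, nor on the parameters $\ep,L$ below. Let $Z$ denote any of the fields $\de_\alpha$, $t\de_i+x_i\de_t$, $t\de_t+x\cdot\nabla_x$. They map regular waves to regular waves.

\begin{lemma}\label{lin}
At every time $t$ we have
\begin{gather}
 \|\de h\|_{L^2}\lesssim1,\qquad\|h\|_{L^{2^*}\cap L^\infty}+\|Zh\|_{L^{2^*}\cap L^\infty}\lesssim\tau^{-1/2},\label{hb}\\
 \|\de z\|_{\Hc}\lesssim K^{-1/2},\quad\|\de z\|_{L^\infty}\lesssim K^{-1}\tau^{-1/2},\quad\|Zz\|_{L^\infty}\lesssim(K\ell)^{-1/2},\label{zb}
\end{gather}
and the same bounds hold for all derivatives of $h$ and $z$. Moreover
\begin{equation}\label{Qb}
\begin{gathered}
 \|Q(h,h)\|_{H^M}\lesssim\tau^{-3/2},\qquad\|Q(z,h)\|_{H^M}\lesssim K^{-1/2}\tau^{-1}\ell^{-1/2},\\
 \|Q(z,z)\|_{W^{M,n}\cap W^{M,\infty}}\lesssim K^{-1}\tau^{-1}\ell^{-1/2}.
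\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{hb} follows from energy conservation and \eqref{decay}; for $n\ge3$ the $L^{2^*}$ norm is $O(\tau^{-(n-1)/n})$. Since $\|P_j\de\zeta(t)\|_{\Hc}\lesssim2^{-|j|}$ for all $t$, we have
$$\|P_j\de z\|_{\Hc}\lesssim K^{-1}\sum_{k=1}^K2^{-|j+k|},$$
and square summation gives the first bound in \eqref{zb}.

Each derivative falling on the $k$th term of $z$ produces a factor $2^{-k}$. Hence for $|\beta|\ge1$ we have $\|\de\de^\beta z\|_{\Hc}\lesssim K^{-1}$ and
$$|\de^\beta z|+|Z\de^\beta z|\lesssim K^{-1}\sum_k2^{-k}(2^k/\tau)^{1/2}\lesssim K^{-1}\tau^{-1/2}.$$
If $Z$ is a boost or the scaling field, it commutes with dilations, and $|Z\zeta(X)|\lesssim\min(|X|,|X|^{-1/2})$ for $X=(t,x)$. Summing over $k$,
$$|Zz|\lesssim K^{-1}\min\big(1,(2^K/\tau)^{1/2}\big)\lesssim(K\ell)^{-1/2},$$
as one sees by treating $\tau\le4^K$ and $\tau>4^K$ separately.

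Finally, Klainerman's identity \cite{Kl}
$$tQ(\phi,\psi)=\de_t\phi\,(t\de_t+x\cdot\nabla_x)\psi-\sum_i\de_i\psi\,(t\de_i+x_i\de_t)\phi$$
gives $|Q(\phi,\psi)|\lesssim\tau^{-1}\sum_Z(|Z\phi||\de\psi|+|\de\phi||Z\psi|)$. Now \eqref{Qb} follows from the Leibniz rule and H\"older's inequality. For the product $|Zh||\de z|$ we use $L^{2^*}\cdot L^n\subset L^2$ and $\Hc\subset L^n$.
\end{proof}

Let $\mathcal C=[-1,0]\times\{|x|\le1\}$. The next lemma is the main step.

\begin{lemma}\label{focus}
Let $\ep>0$ be small, $K\ge K_0(\ep)$ and $L\ge L_0(\ep,K)$. The wave maps $u,v$ with data
$$u(-L)=v(-L)=0,\qquad\de_tu(-L)=2\de_t(z\ee+\ep h)(-L),\qquad\de_tv(-L)=2\ep\,\de_th(-L)$$
exist and are smooth on $[-L,0]\times\R^n$, and
\begin{equation}\label{near}
 \|u-s\ee-\ep h\|_{C^2(\mathcal C)}+\|v-\ep h\|_{C^2(\mathcal C)}\lesssim\ep^3.
\end{equation}
\end{lemma}

\begin{proof}
We treat $u$; for $v$ replace $z$ by $0$. Assume $K\ge\ep^{-2}$. For a wave $\phi$ put
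$$\phi^*(t,x)=-\phi(-2L-t,x),\qquad\bar\phi=\phi+\phi^*.$$
Then $\bar\phi$ has data $(0,2\de_t\phi(-L))$ at $t=-L$. From now on $t\in[-L,0]$. Since $2L+t\ge|t|$, the bounds of Lemma \ref{lin} which do not involve $Z$ hold also for $z^*,h^*$, including \eqref{Qb} when both arguments are starred.

For the mixed terms, note that each $x$ is at distance at least $L+t$ from one of the spheres $|x|=|t|$ and $|x|=2L+t$. We estimate the corresponding factor by \eqref{decay} and the other one in $L^2$, and get
\begin{equation}\label{cross}
 \|Q(\phi,\psi^*)\|_{H^M}\le C_K\tau^{-1/2}\langle L+t\rangle^{-3/2},\qquad\phi,\psi\in\{z,h\}.
\end{equation}

Write $u=\bar z\ee+y$ and $y=\ep\bar h+\rho$. Then $|\bar z|\le s_1$, the function $\rho$ has zero data at $t=-L$, and by \eqref{fermi}
$$\square\rho=F,\qquad F=-\Gamma_1(\bar z,y)\,y\,Q(u,u).$$
Suppose that on some interval $[-L,t']$
\begin{equation}\label{boot}
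 (\tau\ell)^{1/2}\|\de\rho(t)\|_{H^M}+\tau^{1/2}\|\rho(t)\|_{L^\infty}\le\ep.
\end{equation}
Then $u$ stays in a compact part of the chart. The uniformly local space $H^M_{\rm ul}$ is an algebra, is stable under smooth compositions, and multiplies $H^M$. In this space $\bar z$ is bounded and $y$ is $O(\ep\tau^{-1/2})$. Hence $\|F\|_{H^M}\lesssim\|y\,Q(u,u)\|_{H^M}$.

Expand $Q(u,u)$, and leave aside the mixed terms \eqref{cross} and the terms $Q(z,z)$, $Q(z^*,z^*)$. By Lemma \ref{lin} and \eqref{boot}, every other term is $O(\ep^2\tau^{-1}\ell^{-1/2})$ in $H^M$. For the terms $Q(z,z)$ and $Q(z^*,z^*)$, observe that $y$ and its spatial derivatives of order at most $M$ are $O(\ep\tau^{-1/2})$ in $L^{2^*}+L^2$. This follows from \eqref{hb}, \eqref{boot} and, when $n\ge3$, the Sobolev inequality. We may therefore use the last bound in \eqref{Qb}. Altogether
\begin{equation}\label{Fb}
 \|F(t)\|_{H^M}\le C\ep^3\tau^{-3/2}\ell^{-1/2}+C_K\tau^{-1}\langle L+t\rangle^{-3/2}.
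\end{equation}
The integral of the last term over $[-L,0]$ is at most $C_KL^{-1}$.

By the Cauchy--Schwarz inequality on the Fourier side,
$$\Big\|\frac{\sin(\theta\sqrt{-\Delta})}{\sqrt{-\Delta}}f\Big\|_{L^\infty}\lesssim\log^{1/2}(2+|\theta|)\,\|f\|_{H^M}.$$
We have $t-t_1\le|t_1|$ for $t_1\le t\le0$. Thus the energy inequality and Duhamel's formula give
$$\|\de\rho(t)\|_{H^M}\lesssim\int_{-L}^t\|F(t_1)\|_{H^M}dt_1,\qquad
\|\rho(t)\|_{L^\infty}\lesssim\int_{-L}^t\ell(t_1)^{1/2}\|F(t_1)\|_{H^M}dt_1.$$
By \eqref{Fb}, the left side of \eqref{boot} is at most $C\ep^3+C_KL^{-1/2}\log^{1/2}L$. For large $L$ this is at most $2C\ep^3$, which is less than $\ep/2$ for small $\ep$. By continuity and the classical continuation criterion, $u$ is smooth up to $t=0$ and the improved bound holds throughout.

Sobolev embedding and the identity $\de_t^2\rho=\Delta\rho+F$ now give $\|\rho\|_{C^2(\mathcal C)}\lesssim\ep^3$. Finally $\|z-s\|_{C^2(\mathcal C)}\lesssim K^{-1}\sum_k2^{-k}$, while for fixed $K$ the waves $z^*,h^*$ tend to $0$ in $C^2(\mathcal C)$ as $L\to\infty$. This proves \eqref{near}.
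\end{proof}

We can now prove the theorem. For $a,b\in\R^d$ let $\kappa_{s'}(a,b)$ be the value of $\langle R(a,b)b,a\rangle$ at the point $s'\ee$. These numbers determine the components of $R$ at that point. By Lemma \ref{geo} we can therefore choose $\gamma,s,a,b$ with
\begin{equation}\label{kappa}
 \kappa_s(a,b)\ne\kappa_0(a,b).
\end{equation}
By finite propagation speed there is a regular wave $h$ such that
\begin{equation}\label{hlin}
 h(t,x)=(t+x_2)\,a+x_1\,b\qquad\text{on }\mathcal C.
\end{equation}

Let $\mathbf D$ be the covariant derivative along $u$. Commuting derivatives in $\mathbf D^\alpha\de_\alpha u=0$ gives Bochner's formula: for each fixed $\beta$,
$$\tfrac12\square|\de_\beta u|^2=\langle\mathbf D^\alpha\de_\beta u,\mathbf D_\alpha\de_\beta u\rangle-\langle R(\de^\alpha u,\de_\beta u)\de_\beta u,\de_\alpha u\rangle .$$
On $\mathcal C$ we have $\de^2u=O(\ep^3)$, $\Gamma(u)=O(\ep)$ and $\de u=\ep\,\de h+O(\ep^3)$, by \eqref{near}. So the first term on the right is $O(\ep^6)$. Up to $O(\ep^5)$, the second term, with its sign, equals $\ep^4\kappa_s(a,b)$ for $\beta=0,2$, and vanishes for the other $\beta$. The same computation applies to $v$, with $\kappa_0$ in place of $\kappa_s$. Hence on $\mathcal C$
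$$\square\big(|Du|^2-|Dv|^2\big)=c_D\,\ep^4\big(\kappa_s(a,b)-\kappa_0(a,b)\big)+O(\ep^5),$$
where $c_D=2,2,4$ for $D=\de_t,\nabla_x,\de$. Integrate against a fixed test function of integral one supported inside $\mathcal C$, and move $\square$ onto it. Since $|Du|+|Dv|\lesssim\ep$ on $\mathcal C$, we obtain for small $\ep$
\begin{equation}\label{low}
 \sup_{-1\le t\le0}\big\|\,|Du(t)|-|Dv(t)|\,\big\|_{L^n}\gtrsim\ep^3,
\end{equation}
uniformly in $K$ and $L$.

For large $L$ the initial velocities are supported in $|x|\le2L$. Replace $u(t,x)$ by $u(Lt/T-L,Lx/T)$, and likewise $v$. The new maps are defined on $[0,T]\times\R^n$, start from the constant $p$, and have velocities supported in $|x|\le2T$. The rescaling preserves the $L^n$ norm in \eqref{low} and the $\Hc$ norms of the velocities. On functions supported in a fixed ball, the $\Hc$ norm controls the $H^{n/2-1}$ norm. Thus by \eqref{zb}
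$$\|v_1\|_{H^{n/2-1}}\le C_T\,\ep,\qquad\|u_1-v_1\|_{H^{n/2-1}}\le C_TK^{-1/2}.$$
Fix $\ep$ small, with $C_T\ep<r/2$, and let $K\to\infty$, taking $L$ large enough for each $K$. This gives the required sequences. \qed

\section{Proof of Theorem \ref{thm2} and of Theorem \ref{thm1}(ii)}

Theorem \ref{thm1}(ii) follows at once from Theorem \ref{thm2}. Indeed, we may lift to the universal cover. For $u_0\equiv p$ the constant frame is Coulomb, with $A=0$ and $\psi=(u_1,0,\dots,0)$. Then $|Du|$ is the length of the corresponding components of $\Psi$, and \eqref{lip} applies together with $\Hc\subset L^n$.

We turn to Theorem \ref{thm2}. Recall that $[\gk,\gk]\subset\gk$, $[\gk,\gp]\subset\gp$ and $[\gp,\gp]\subset\gk$. For a $\mathfrak g$-valued one-form $\omega=A+\psi$ put
$$B(\omega)=[A^\alpha,\psi_\alpha],\qquad\theta(\omega)=\de^\alpha\omega_\alpha+B(\omega).$$
If $\omega=U^{-1}dU$, the $\gp$ component of $\theta(\omega)$ represents $\mathbf D^\alpha\de_\alpha u$. Hence $U\cdot p$ is a wave map if and only if $\theta(\omega)\in\gk$. Replacing $U$ by $Ue^w$ changes $\omega$ into
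$$E(w)\omega+V(w)dw,\qquad\text{where}\quad E(w)=e^{-\ad w},\quad V(w)=\int_0^1e^{-r\ad w}\,dr .$$

We look for a frame which is formally an infinite product $\cdots e^{w_{k-1}}e^{w_k}e^{w_{k+1}}\cdots$, where $w_k$ is $\gp$-valued and concentrated near frequency $2^k$. We require that \emph{each} partial product $\cdots e^{w_{k-1}}e^{w_k}$ be the frame of a wave map. Write $E_k=E(w_k)$, and similarly for other functions of $w_k$. The forms associated with the partial products are
\begin{equation}\label{omk}
 \omega^k=\sum_{a\le k}E_k\cdots E_{a+1}V_a\,dw_a,\qquad\text{so that}\quad\omega^k=E_k\omega^{k-1}+V_k\,dw_k.
\end{equation}
Differentiation gives
\begin{gather}
 \theta(\omega^k)=E_k\theta(\omega^{k-1})+V_k\square w_k+q_k,\label{rec}\\
 q_k=(\de^\alpha E_k)\omega^{k-1}_\alpha+(\de^\alpha V_k)\de_\alpha w_k+B(\omega^k)-E_kB(\omega^{k-1}).\notag
\end{gather}
For small $w\in\gp$ we have $\mathfrak g=\gk\oplus V(w)\gp$. Accordingly we write $X=\pi(w)X+V(w)\lambda(w)X$, with $\pi(w)X\in\gk$ and $\lambda(w)X\in\gp$. The maps $\pi,\lambda$ are analytic in $w$, and at $w=0$ they are the projections onto $\gk$ and $\gp$. Define
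$$\beta^k=\sum_{c\le k}(\pi_kE_k)\cdots(\pi_{c+1}E_{c+1})\,\pi_cq_c\in\gk,$$
so that $\beta^k=\pi_k(E_k\beta^{k-1}+q_k)$. The system we shall solve is
\begin{equation}\label{sys}
 \square w_k=\cF_k(w),\qquad\cF_k(w)=-\lambda_k(E_k\beta^{k-1}+q_k),\qquad k\in\Z.
\end{equation}
All these series converge uniformly if $|w_l|+2^{-l}|\de w_l|$ is small, uniformly in $l$. In that case $\omega^k=O(2^k)$ and $q_k,\beta^k=O(2^{2k})$. We allow complex values of $w$, and use a fixed basis of $\gp$.

\begin{lemma}\label{struct}
We have
$$\cF_k(w)=\sum_{a\le b\le k}G^k_{ab}(w_a,\dots,w_k)\,Q(w_a,w_b),$$
where $Q(w_a,w_b)\in\gp\otimes\gp$ and the coefficients are holomorphic for $\max_l|w_l|\le r_0$. With $r_0,C>0$ independent of $a,b,k$:
\begin{enumerate}
\item $|G^k_{ab}|\le C\exp\big(C\sum_{l=a}^k|w_l|\big)$;
\item if $b<k$, then $G^k_{ab}=0$ whenever $w_k=0$;
\item $G^k_{ab}(0)=0$.
\end{enumerate}
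\end{lemma}

\begin{proof}
The coefficient of $dw_a$ in $\omega^c$ depends only on $w_a,\dots,w_c$. This gives the stated form and the holomorphy. Let $\Pi=\exp(C\sum_{l=a}^k|w_l|)$. For $c\le k$, the coefficients of $dw_a$ and $dw_b$ in $\omega^c$ are $O(\Pi)$.

The coefficient of $Q(w_a,w_b)$ in $q_c$ is zero for $c<b$, and it is $O(\Pi^2)$ for $c=b$. For $c>b$ it comes only from
$$B(E_c\omega^{c-1})-E_cB(\omega^{c-1}),$$
so it is $O(|w_c|\Pi^2)$. The restriction of $\pi_lE_l$ to $\gk$ has norm at most $1+C|w_l|$. Summing over $c$ we get $|G^k_{ab}|\lesssim(1+\sum_{c=a}^k|w_c|)\Pi^3$, which is (1).

If $b<k$ and $w_k=0$, then $q_k$ does not contribute, and $\lambda_kE_k\beta^{k-1}=0$ because $\beta^{k-1}\in\gk$. This proves (2), and also (3) for $b<k$.

For $b=k$ only $q_k$ contributes. When all the undifferentiated $w_l$ vanish, the forms $\omega^k,\omega^{k-1}$ are $\gp$-valued and the terms $B$ vanish. Moreover $\de E_k=-\ad\de w_k$ and $\de V_k=-\frac12\ad\de w_k$. So the coefficients of $q_k$ lie in $[\gp,\gp]\subset\gk$, and they are annihilated by $\lambda(0)$.
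\end{proof}

Thus the nonlinearity is at least cubic, and in each of its monomials the lowest index is carried by a differentiated factor. This is what makes it perturbative.

Fix $T>0$. We use the spaces $\cS_k,\cN_k$ of functions on $[-T,T]\times\R^n$, the number $\sigma>0$ and the function $\Lambda$ defined in the Appendix. No constant will depend on $T$. Let $\cS$ be the space of sequences $w$ with $\|w\|_\cS^2=\sum_k\|w_k\|_{\cS_k}^2<\infty$. By \eqref{en} and Bernstein's inequality,
\begin{equation}\label{bern}
 |w_k|+2^{-k}|\de w_k|+2^{-2k}|\nabla_x\de w_k|\lesssim\|w_k\|_{\cS_k}.
\end{equation}

\begin{lemma}\label{cubic}
If $\|w\|_\cS$ is small, the Taylor series of $\cF_k$ converges absolutely in $\cN_k$, and
$$\|\cF_k(w)\|_{\cN_k}\lesssim\|w\|_\cS^2\,\|w_k\|_{\cS_k}.$$
\end{lemma}

\begin{proof}
Let $\|w\|_\cS\le\ep$, and write $\|w_l\|$ for $\|w_l\|_{\cS_l}$. By Lemma \ref{struct}, the monomials of $\cF_k$ have the form
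$$Q(w_a,w_b)\,w_{l_3}\cdots w_{l_r},\qquad r\ge3,$$
where we omit the component indices. All of $b,l_3,\dots,l_r$ lie in $[a,k]$, and at least one of them equals $k$. Let $\nu$ be the second largest of the $r$ indices, counted with multiplicity. By Lemma \ref{multi} of the Appendix, the $\cN_k$ norm of the monomial is at most
$$C^r2^{-\sigma(\nu-a)}\ep^{r-3}\|w_a\|\,\|w_\nu\|\,\|w_k\|.$$

Fix $a$ and $\nu$, and put $m=\nu-a+2$. The monomials with these values involve only the indices $a,\dots,\nu,k$. So there are at most $m$ choices of $b$, and at most $dm$ scalar variables. Apply Cauchy's estimates on a polydisc of radius $\varrho$ in these variables, the others being set to zero. By Lemma \ref{struct}(1), the coefficients are at most $C\varrho^{2-r}e^{C\varrho m}$.

For multi-indices $\mathbf m$ in $dm$ variables and $0<x<1$ we have $\sum_{\mathbf m\ne0}x^{|\mathbf m|-1}\le dm(1-x)^{-dm}$. Hence the total contribution of the pair $(a,\nu)$ is at most
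$$C_\varrho\,m^2e^{C\varrho m}(1-C\ep/\varrho)^{-dm}\,2^{-\sigma m}\,\|w_a\|\,\|w_\nu\|\,\|w_k\|.$$
Choose first $\varrho$ and then $\ep$ small. The factor in front of the norms is then $O(2^{-\sigma(\nu-a)/2})$, and the sum over $a\le\nu$ is bounded by Young's inequality.
\end{proof}

For $\mu\in\{0,3\}$ let
$$\cH_\mu=\Hc\cap\dot H^{n/2-1+\mu}.$$
Let $X_\mu\subset\cH_\mu$ be the subspace of $\gp$-valued $F=(F_0,\dots,F_n)$ such that $(F_1,\dots,F_n)$ is curl free. The corresponding orthogonal projection is denoted by $\mathbb P$.

\begin{lemma}\label{solve}
For $F$ in a small ball of $X_0$, the system \eqref{sys} has a global solution with $\de w_k(0)=P_kF$. It depends holomorphically on $F$, is real for real $F$, and satisfies
\begin{equation}\label{wk}
 \|w_k\|_{\cS_k}\lesssim\|P_kF\|_{\Hc}
\end{equation}
uniformly in $T$. If in addition $F$ is real and belongs to $X_3$, then $\omega=\lim_{k\to\infty}\omega^k$ exists in $C^1$. It has the form $U^{-1}dU$, and $U\cdot p$ is a $C^2$ wave map on $\R\times\R^n$.
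\end{lemma}

\begin{proof}
Let $w_k^{\rm lin}$ be the free wave with $\de w_k^{\rm lin}(0)=P_kF$, and let $\square^{-1}$ be the Duhamel operator. By \eqref{en} and Lemma \ref{cubic}, the map $w\mapsto\square^{-1}\cF(w)$ is holomorphic on a ball of $\cS$ and is $O(\|w\|_\cS^3)$. By Cauchy's estimates it is a contraction on a smaller ball. So the iterates for
$$w=w^{\rm lin}+\square^{-1}\cF(w)$$
converge to a solution which is holomorphic in $F$. The iterates do not depend on $T$, hence the solution is global. Estimate \eqref{wk} follows from Lemma \ref{cubic} by absorption.

Now let $F\in X_3$ be real, so that $\|w_k\|_{\cS_k}\lesssim\min(1,2^{-3k})$. By Lemma \ref{struct}(1),(2) and \eqref{bern} we have $|\cF_k|\lesssim2^{2k}\|w_k\|_{\cS_k}$. Hence $\de_t^2w_k$ obeys the same bound as $\nabla_x\de w_k$ in \eqref{bern}.

It follows that the products $\cdots E_{a+2}E_{a+1}$ converge in $C^1$. For $a<0$ their $C^1$ norms are $O(2^{|a|/2})$, if the ball is small enough. Therefore the Maurer--Cartan forms of $e^{w_{-k}}\cdots e^{w_k}$ converge in $C^1$ to $\omega$. In particular $\omega$ is flat. So $\omega=U^{-1}dU$ for a $C^2$ map $U:\R\times\R^n\to G$, unique up to a constant left factor.

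By \eqref{rec} and \eqref{sys},
$$\theta(\omega^k)-\beta^k=E_k\big(\theta(\omega^{k-1})-\beta^{k-1}\big).$$
Both $\theta(\omega^k)$ and $\beta^k$ are $O(2^{2k})$ as $k\to-\infty$, while $|E_k|\le2$. Iterating, we find $\theta(\omega^k)=\beta^k\in\gk$. Hence $\theta(\omega)\in\gk$.
\end{proof}

It remains to pass to the Coulomb gauge. This is done at fixed time, with the help of the spaces
$$\cB_\mu=\dot B^{n/2-1}_{2,1}\cap\dot B^{n/2-1+\mu}_{2,1},\qquad\cA_\mu=\dot B^{n/2}_{2,1}\cap\dot B^{n/2+\mu}_{2,1}.$$
By the usual paraproduct estimates, $\cA_\mu$ is an algebra which acts by multiplication on $\cB_\mu$ and on $\cH_\mu$.

\begin{lemma}\label{coul}
Let $\mu\in\{0,3\}$. On a small ball of $X_\mu$ there is a bounded holomorphic map $F\mapsto\Psi\in C_b(\R;\cH_\mu)$ with
$$\|\Psi(0)-F\|_{\cH_\mu}\lesssim\|F\|^2_{X_\mu}.$$
The two maps agree for small $F\in X_3$. If such an $F$ is real, then $\Psi(t)$ represents $\de u(t)$, where $u=U\cdot p$, in a Coulomb frame whose connection form is $O(\|F\|_{X_3}^2)$ in $\cH_3$.
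\end{lemma}

\begin{proof}
Put $m_j=1+2^{\mu j}$ and $c_k=m_k\|P_kF\|_{\Hc}$, so that $\|c\|_{\ell^2}\lesssim\|F\|_{X_\mu}$. We have $2^{\sigma|j-k|}m_j\le2^{\Lambda(j-k)}m_k$. Hence \eqref{wk} and \eqref{en} give, at every time,
$$\sum_j2^{\sigma|j-k|}m_j\|P_j\de w_k\|_{\Hc}\lesssim c_k.$$
Thus $\|w_k\|_{\cA_\mu}\lesssim c_k$ and $\|\sum_k\de w_k\|_{\cH_\mu}\lesssim\|F\|_{X_\mu}$.

By the inequalities of H\"older and Bernstein,
$$\|P_if\,P_j\varphi\|_{\cB_\mu}\lesssim2^{-(i-j)_+}m_im_j\|P_i\nabla_xf\|_{\Hc}\|P_j\varphi\|_{\Hc}.$$
Since $l-a\le|i-l|+(i-j)_++|j-a|$, we deduce
$$\|w_l\,\de w_a\|_{\cB_\mu}\lesssim2^{-\sigma(l-a)}c_ac_l\qquad(l\ge a).$$
Now telescope the products in \eqref{omk}:
$$\omega-\sum_adw_a=\sum_a(V_a-1)dw_a+\sum_{a<l}(E_l-1)E_{l-1}\cdots E_{a+1}V_a\,dw_a.$$
In each matrix entry we pair a factor $w_l$ from $E_l-1$, or $w_a$ from $V_a-1$, with $dw_a$. The other factors are estimated in $\cA_\mu$ with a unit adjoined. For small $F$, the $\cB_\mu$ norm of the right side is then at most
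$$C\sum_{a\le l}2^{-\sigma(l-a)}(1+C\|F\|_{X_\mu})^{l-a}c_ac_l\lesssim\|F\|_{X_\mu}^2.$$
This series defines $\omega(t)=A+\psi$ for all small $F\in X_\mu$, holomorphically in $F$ and continuously in $t$. Since $\sum_a dw_a$ is $\gp$-valued, we have $\|A\|_{\cB_\mu}\lesssim\|F\|_{X_\mu}^2$.

By contraction, the equation
$$\xi=-\Delta^{-1}\sum_{j=1}^n\de_j\big(E(\xi)A_j+(V(\xi)-1)\de_j\xi\big)$$
has a unique small $\gk$-valued solution $\xi\in\cA_\mu$. It is holomorphic in $A$ and is $O(\|F\|_{X_\mu}^2)$. The connection form $E(\xi)A_j+V(\xi)\de_j\xi$ of the frame $Ue^\xi$ is divergence free. We set $\Psi=E(\xi)\psi$. Since $\sum_k\de w_k(0)=F$, all the assertions follow.
\end{proof}

We now conclude. By the inverse function theorem, the map $F\mapsto\mathbb P\Psi(0)$ has a holomorphic inverse $\Theta$ near $0$, both in $X_0$ and in $X_3$, and the two inverses are compatible. Consider the composition
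\begin{equation}\label{flow}
 \psi\longmapsto F=\Theta(\mathbb P\psi)\longmapsto\Psi .
\end{equation}
It is bounded and holomorphic from a ball of $\Hc$ into $C_b(\R;\Hc)$, hence Lipschitz on a smaller ball. We must check that it describes the solution with given data.

Let $U_0$ be the frame in the statement of the theorem, and let $(A,\psi)$ now denote its components. The whole construction commutes with the dilations $F\mapsto2^iF(2^i\,\cdot)$, which only shift the index $k$. These dilations preserve the $\Hc$ norm, and make the $\dot H^{n/2+2}$ norm as small as we wish. We may therefore assume that $(A,\psi)$ is $O(\ep)$ in $\cH_3$. Then $F=\Theta(\mathbb P\psi)$ is real and is $O(\ep)$ in $X_3$. Lemmas \ref{solve} and \ref{coul} give a wave map $u$, and a Coulomb frame $U_0'=U(0)e^{\xi(0)}$ along $u(0)$.

Let $\eta$ be the difference of the spatial Maurer--Cartan forms of $U_0'$ and $U_0$. It belongs to $\cH_3\subset L^{2n}$. It is divergence free, because both frames are Coulomb and $\mathbb P\Psi(0)=\mathbb P\psi$. Both forms are flat and are $O(\ep)$ in $L^n$. So the Hardy--Littlewood--Sobolev inequality gives
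$$\|\eta\|_{L^{2n}}\lesssim\|\operatorname{curl}\eta\|_{L^{2n/3}}\lesssim\ep\|\eta\|_{L^{2n}},$$
and $\eta=0$. After multiplying $U$ on the left by a constant, we have $U_0'=U_0$. Since also $\Psi_0(0)=\psi_0$, the map $u$ has data $(u_0,u_1)$.

Finally, a $C^2$ solution of \eqref{wm} with smooth data is unique and smooth, by the classical local theory applied in small cones. Hence \eqref{flow} is the solution map, and Theorem \ref{thm2} is proved. \qed

\section{Proof of Proposition \ref{prop1}}

The second fundamental form of $N$ does not vanish identically. So there are a point $q\in N$ and a unit speed geodesic with $\gamma(0)=q$ and $\gamma''(0)\ne0$ in $\R^m$. For small $s$ we have $\gamma'(s)\ne\gamma'(0)$, and $\gamma$ is defined near $[-s_1,s_1]$.

Apply Lemma \ref{focus} with base point $q$, taking $a=\ee$ and $b=0$ in \eqref{hlin}. Regarding $u,v$ as maps into $\R^m$, we get on $\mathcal C$
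$$\de_\beta(u-v)=\ep\,(\gamma'(s)-\gamma'(0))+O(\ep^2),\qquad\beta=0,2.$$
Hence $\|D(u-v)(0)\|_{L^n}\gtrsim\ep$.

If $N$ is not locally symmetric, choose instead $q$ and $\gamma$ with $\nabla_{\gamma'(0)}R\ne0$. Then \eqref{kappa} holds for some small $s$ and some $a,b$. So \eqref{low} holds, and it implies the lower bound for $D(u-v)$ as well.

In both cases, for any $T'>0$, the rescaling at the end of Section \ref{sec2} produces sequences of solutions on $[0,T']$ with the required instability. They have initial position $q$ and velocities of norm less than $r/2$, and they equal $q$ for $|x|\ge3T'$.

We insert these solutions into a perturbation of $f$. Take $x_0$ such that $f=(p,0)$ near $x_0$, and a smooth path $\varphi:[0,1]\to N$ from $p$ to $q$. Let $\chi\in C_0^\infty(\R^n;[0,1])$ equal $1$ near $0$, and put
$$\chi_J(x)=\frac1J\sum_{k=J}^{2J-1}\chi(2^k(x-x_0)).$$
As in Lemma \ref{lin}, $\|\chi_J\|_{H^{n/2}}\lesssim J^{-1/2}$. By Moser's estimate the same bound holds for $\varphi(\chi_J)-p$. For large $J$, the pair $(f_0+\varphi(\chi_J)-p,\,f_1)$ is therefore a smooth datum with values in $TN$, within $r/2$ of $f$, and equal to $(q,0)$ near $x_0$.

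For small $T'\le T$, its solution is smooth on $[0,T']\times\R^n$ and equals $q$ on the cylinder $[0,T']\times\{|x-x_0|\le4T'\}$. On this cylinder we replace it by the solutions constructed above, translated to $x_0$. The resulting wave maps have all the stated properties. \qed

\section{Appendix}

Here we prove the multilinear estimate used in Lemma \ref{cubic}. It rests on the following part of Tao's theorem on the function spaces for wave maps, which builds on \cite{Tat2}.

\begin{thm}[{\cite[Theorem 3]{T2}}]\label{tao}
Let $n\ge2$. There are $\delta\in(0,1)$ and, for each $T>0$, Banach spaces $\mathsf S_j,\mathsf N_j$ $(j\in\Z)$ of functions on $[-T,T]\times\R^n$, invariant under spatial translations, with the following properties. Let $\phi,\phi_i,F$ be Schwartz functions with spatial frequencies $|\xi|\sim2^j,2^{j_i},2^{j'}$ respectively. Then, with constants independent of $T$,
\begin{gather}
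 \sup_t\|\de\phi(t)\|_{\Hc}\lesssim\|\phi\|_{\mathsf S_j}\lesssim\|\de\phi(0)\|_{\Hc}+\|\square\phi\|_{\mathsf N_j},\label{en}\\
 \|P_j(\phi_1F)\|_{\mathsf N_j}\lesssim2^{-\delta(j'-j)_+}\|\phi_1\|_{\mathsf S_{j_1}}\|F\|_{\mathsf N_{j'}},\label{prod}\\
 \|P_j(Q(\phi_1,\phi_2)\phi_3)\|_{\mathsf N_j}\lesssim2^{-\delta|j-\max_ij_i|}\,2^{-\delta(j_3-\min(j_1,j_2))_+}\prod_{i=1}^3\|\phi_i\|_{\mathsf S_{j_i}}.\label{tri}
\end{gather}
\end{thm}

In \cite{T2} the product estimate is given for $\phi_1$ in an algebra $S(c)$ attached to a frequency envelope $c$. The form \eqref{prod} follows by choosing an envelope which peaks at $j_1$.

Put $\sigma=\delta/4$, and define
$$\Lambda(i)=4i\quad(i\ge0),\qquad\Lambda(i)=\sigma|i|\quad(i<0).$$
The function $\Lambda$ is subadditive, and $\Lambda(i)\ge\sigma|i|$. Let $\cS_k$ and $\cN_k$ be the completions of the Schwartz functions with spatial frequencies in compact subsets of $\R^n\setminus\{0\}$, under the norms
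$$\|\phi\|_{\cS_k}=\sum_j2^{\Lambda(j-k)}\|P_j\phi\|_{\mathsf S_j},\qquad\|F\|_{\cN_k}=\sum_j2^{\Lambda(j-k)}\|P_jF\|_{\mathsf N_j}.$$
By \eqref{en}, the operator $\square^{-1}:\cN_k\to\cS_k$ is bounded.

\begin{lemma}\label{multi}
Let $r\ge3$ and $\phi_i\in\cS_{k_i}$ for $1\le i\le r$, where $k_1=\min_ik_i$. Let $k$ and $\nu$ be the largest and the second largest of the $k_i$, counted with multiplicity. Then
$$\|Q(\phi_1,\phi_2)\phi_3\cdots\phi_r\|_{\cN_k}\le C^r2^{-\sigma(\nu-k_1)}\prod_{i=1}^r\|\phi_i\|_{\cS_{k_i}}.$$
\end{lemma}

\begin{proof}
By density and dyadic decomposition, it suffices to consider Schwartz functions $\phi_i$ of frequency $2^{j_i}$ with $\|\phi_i\|_{\mathsf S_{j_i}}=1$. For these we must bound the product $\Phi$ in $\cN_k$ by $C^r2^{-\sigma(\nu-k_1)}\prod_i2^{\Lambda(j_i-k_i)}$.

Let $J$ and $J'$ be the largest and the second largest of the $j_i$. We may assume $j_3=\max_{i\ge3}j_i$. Then $J'\le\max(j_3,\min(j_1,j_2))$, so that
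$$(j_3-\min(j_1,j_2))_+\ge(J'-j_1)_+ .$$
Consider the auxiliary norm $\sum_j2^{-2\sigma j}\|P_jF\|_{\mathsf N_j}$. By \eqref{tri}, the function $Q(\phi_1,\phi_2)\phi_3$ has auxiliary norm $O(2^{-2\sigma J}2^{-\delta(J'-j_1)_+})$. By \eqref{prod}, multiplication by each further $\phi_i$ is bounded for this norm. Hence
$$\|P_j\Phi\|_{\mathsf N_j}\le C^r2^{2\sigma(j-J)}2^{-\delta(J'-j_1)_+}.$$
Moreover $P_j\Phi=0$ for $2^j>Cr2^J$. Using $\Lambda(j-k)\le\Lambda(j-J)+\Lambda(J-k)$ and summing over $j$, we get, with a larger $C$,
$$\|\Phi\|_{\cN_k}\le C^r2^{\Lambda(J-k)}2^{-\sigma(J'-j_1)_+}.$$
It remains to check that
\begin{equation}\label{comb}
 \Lambda(J-k)+\sigma(\nu-k_1)\le\sum_i\Lambda(j_i-k_i)+\sigma(J'-j_1)_+ .
\end{equation}
Since $r\ge3$, there are distinct indices $i',i''\ne1$ with $k_{i'}=k$ and $k_{i''}=\nu$.

Suppose first that $J\le k$. We have $j_{i'}+j_{i''}\le J+J'$. So the terms $i=1,i',i''$ of the sum add up to at least
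$$\sigma\big[(j_1-k_1)+(k-j_{i'})+(\nu-j_{i''})\big]\ge\sigma(k-J)+\sigma(\nu-k_1)-\sigma(J'-j_1).$$
This gives \eqref{comb}.

Suppose next that $J>k$, and choose $i_0$ with $j_{i_0}=J$. Then
$$\Lambda(j_{i_0}-k_{i_0})=\Lambda(J-k)+4(k-k_{i_0}).$$
If $i_0=1$, this already gives \eqref{comb}. Otherwise pick $i\in\{i',i''\}$ different from $i_0$. Then $k_i\ge\nu$ and $j_i\le J'$, so that
$$\Lambda(j_1-k_1)+\Lambda(j_i-k_i)\ge\sigma(\nu-k_1)-\sigma(J'-j_1).$$
Adding the term $i_0$, we obtain \eqref{comb} again.
\end{proof}

\end{document}
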